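\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{known}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cQ}{\mathcal{Q}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Point source inverse backscattering]{Global uniqueness and stability for point source inverse backscattering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The point source inverse backscattering problem asks for a compactly supported potential, given the echoes that return to the points where impulses were emitted. We prove that every bounded potential is determined by these data on any smooth hypersurface that is not real analytic, for example on a sphere with an arbitrarily small dent. If the hypersurface is also convex and encloses the potential, this formally determined problem is Lipschitz stable on bounded sets of smooth potentials. Echoes on an arbitrarily small open set, recorded for a finite time independent of the potential, give logarithmic stability. The potentials are not assumed to be small, symmetric or generic. The proofs rest on a formula that extracts averages of the scattering amplitude, at all scattering angles, from the diagonal of the Green function.
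\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

The inverse backscattering problem is to find an inhomogeneous medium from the waves that it reflects straight back to their source. In the far field version, a plane wave is sent from each direction and observed in the opposite one. In the point source version, an impulse is emitted at each point of a hypersurface and its echo is recorded at that point alone. In $\R^n$ both the data and the unknown are then functions of $n$ variables, so the problem is formally determined. Whether such data determine an arbitrary compactly supported potential is a long-standing question, see \cite{RU1,RU2}.

For far field data, Eskin and Ralston \cite{ER} proved local uniqueness near generic potentials, and Stefanov \cite{S2} proved generic uniqueness. Uniqueness also holds for small potentials \cite{La}, for ordered pairs of potentials \cite{S1}, and for sound speeds close to a constant \cite{SU1}. Singularities of the potential were recovered in \cite{GU,RV}. Rakesh and Uhlmann showed in dimension three that two potentials with the same data coincide if their difference is angularly controlled, meaning that on each sphere about the origin the $L^2$-norm of its angular derivatives is bounded by a fixed multiple of its own $L^2$-norm. They treated the far field in \cite{RU1} and point sources on a sphere in \cite{RU2}. Under the same condition Bl{\aa}sten \cite{Bl} obtained logarithmic stability for point sources. Echoes on an open set were used by Lassas, P\"aiv\"arinta and Saksman \cite{LPS} to find the principal symbol of the covariance of a random potential. All of these uniqueness theorems restrict the medium. The purpose of this paper is to remove the restrictions on the medium in the point source problem, at the price of a mild condition on the set of sources.

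When sources and receivers vary independently, uniqueness follows from the high frequency limit of the scattering amplitude near the forward direction \cite{Fa}. Backscattering seems to exclude this argument. A wave of frequency $k$ which returns to its source probes the potential at the frequency $2k$, so the low frequencies of the potential are seen only where multiple scattering is strong. We show that an average of the forward amplitude is nevertheless contained in the echoes, and can be reached by analytic continuation in the position of the source.

Coincident sources and receivers are the usual arrangement in radar, sonar and pulse-echo ultrasound, and they appear as zero-offset data in seismology \cite{Cl}. Such data are commonly interpreted by neglecting multiple scattering. Our results concern the full nonlinear problem.

\smallskip
Let $n\geqslant 2$, let $B$ be the open unit ball of $\R^n$, and put $X=\R^n\setminus\overline B$. A \emph{potential} is a complex valued function $q\in L^\infty(\R^n)$ vanishing on $X$. We write $\cQ(\Lambda)$ for the potentials with $\|q\|_{L^\infty}\leqslant\Lambda$, and $\cQ^k(\Lambda)$ for those with $\|q\|_{C^k(\R^n)}\leqslant\Lambda$. For $y\in X$, let $u_q(x,t;y)$ solve
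\begin{equation}\label{wave}
(\partial_t^2-\Delta+q)u_q=\delta(t)\,\delta(x-y),\qquad u_q=0\ \text{ for }t<0.
\end{equation}
The \emph{backscattering data}, or the \emph{echo}, of $q$ is
$$b_q(x,t)=(u_q-u_0)(x,t;x),\qquad x\in X .$$
For each $x$ this is a distribution in $t$, see Section \ref{subsec-green}.

\begin{definition}\label{def-sets}
(1) A compact smooth hypersurface $\Gamma\subset X$ \emph{surrounds} $B$ if every half-line issuing from a point of $\overline B$ meets $\Gamma$ exactly once, and transversally. Such a hypersurface is a radial graph over the unit sphere, and we use the $C^\infty$-topology of the radial functions.

(2) A subset of $X$ is a \emph{uniqueness set} if the only real analytic function on $X$ that vanishes on it is zero.
\end{definition}

Here smooth means $C^\infty$. The boundary of any smooth bounded convex domain containing $\overline B$ surrounds $B$. Nonempty open subsets of $X$ are uniqueness sets, and so are smooth hypersurfaces which are not real analytic (Lemma \ref{malgrange}).

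Our main result is the following.

\begin{theorem}\label{main}
Let $\Gamma\subset X$ be a smooth hypersurface which is not real analytic.
\begin{enumerate}[(1)]
\item If two potentials satisfy $b_{q_1}=b_{q_2}$ on $\Gamma\times(0,\infty)$, then $q_1=q_2$.
\item Suppose that $\Gamma$ surrounds $B$, and put $\mu=(5-n)/2$. For every $\Lambda>0$ there are $T,C>0$ such that all $q_1,q_2\in\cQ^{5n}(\Lambda)$ satisfy
$$C^{-1}\|q_1-q_2\|_{L^2}\leqslant\|b_{q_1}-b_{q_2}\|_{L^2(\Gamma;H^{\mu}(0,T))}\leqslant C\|q_1-q_2\|_{L^2}.$$
The estimate holds with the same $T$ and $C$ for all hypersurfaces in a neighborhood of $\Gamma$, analytic or not.
\end{enumerate}
\end{theorem}

If the sources fill an open set, it can be arbitrarily small, and the time of observation does not depend on the potentials.

\begin{theorem}\label{open}
Let $U$ be a nonempty open set with compact closure in $X$. There is $T=T(n,U)$ such that $b_q|_{U\times(0,T)}$ determines the potential $q$. Moreover, if $q_1,q_2\in\cQ(\Lambda)$, $0<\delta<1/2$ and
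$$\|b_{q_1}-b_{q_2}\|_{L^2(U;H^{-n}(0,T))}\leqslant\delta,$$
then
$$\|q_1-q_2\|_{H^{-n}(\R^n)}\leqslant C(n,U,\Lambda)\,|\log\delta|^{-1}.$$
\end{theorem}

\begin{remark}
Theorem \ref{main} does not cover the exact sphere of \cite{RU2}, nor the far field. To our knowledge uniqueness for arbitrary potentials is still open in these two cases. The theorem does apply to a sphere with any small smooth dent, and for each $\Lambda$ it gives Lipschitz stability on an open and dense set of surrounding hypersurfaces. The proof of part (1) works for every uniqueness set. Hence, if $q_1\neq q_2$, the radii of the spheres about the origin on which their echoes agree form a discrete subset of $(1,\infty)$.
\end{remark}

The method also recovers coefficients of the principal part. In the next theorem the echo is defined as before, by subtracting the free Euclidean wave.

\begin{theorem}\label{speed}
Let $E\subset X$ be a uniqueness set.
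\begin{enumerate}[(1)]
\item Let $c,a$ be bounded measurable functions with $\inf c>0$ and $a\geqslant0$, such that $c=1$ and $a=0$ on $X$. The echo of $c^{-2}\partial_t^2+a\partial_t-\Delta$ on $E\times(0,\infty)$ determines both $c$ and $a$.
\item Let $n=2$. Let $(M,g)$ be a smooth, complete, connected Riemannian surface without boundary, which outside a compact set is the Euclidean domain $\{|x|>1/2\}$. The echo of $\partial_t^2-\Delta_g$ on $E\times(0,\infty)$ determines $(M,g)$ up to isometry among such surfaces.
\end{enumerate}
\end{theorem}

All three theorems come from one linear statement, in which the medium does not appear. For $\kappa>0$, let $\Phi_\kappa$ be the decaying fundamental solution of $-\Delta+\kappa^2$. Write
$$\Phi_\kappa^x(z)=\Phi_\kappa(z-x),\qquad e_\zeta(z)=e^{\zeta\cdot z}\quad(\zeta\in\C^n).$$
Given a bounded bilinear form $\K$ on $C(\overline B)$, we define its \emph{diagonal} and its \emph{mean amplitude} by
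\begin{equation}\label{def-dm}
d_\K(x)=\K(\Phi_\kappa^x,\Phi_\kappa^x),\qquad
m_\K(\sigma,\theta)=\int_{S^{n-1}\cap\theta^\perp}\K\big(e_{\sigma\theta+\varrho\omega},e_{\sigma\theta-\varrho\omega}\big)\,d\omega .
\end{equation}
Here $x\in X$, $\theta\in S^{n-1}$, $\sigma\in\C$, $\varrho^2=\kappa^2-\sigma^2$, and $d\omega$ is the uniform probability measure. The integral is even in $\varrho$, so $m_\K$ is an entire function of $\sigma$. When $\K$ is the transition operator of a scatterer, $d_\K$ is its echo at an imaginary frequency, and $m_\K$ is its scattering amplitude averaged over all pairs of waves with a given momentum transfer.

\begin{theorem}\label{key}
Let $\K$ be a bounded bilinear form on $C(\overline B)$.
\begin{enumerate}[(1)]
\item If $\kappa>0$ and $d_\K$ vanishes on a uniqueness set, then $m_\K=0$.
\item For $U$ as in Theorem \ref{open}, there are $N,C\geqslant1$, depending only on $n$ and $U$, such that for all $\kappa\geqslant1$,
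$$\sup_{|\sigma|\leqslant\kappa,\ \theta\in S^{n-1}}|m_\K(\sigma,\theta)|\leqslant C\Big(e^{N\kappa}\|d_\K\|_{L^2(U)}+e^{-\kappa}\|\K\|\Big).$$
\end{enumerate}
\end{theorem}

The reason for Theorem \ref{key} is that the integrals of $d_\K$ over parallel hyperplanes form a Laplace transform of $m_\K$. This follows from the plane wave expansion of $\Phi_\kappa$, used in both variables as in the midpoint-offset analysis of seismic data \cite{Cl}. The product of the two exponentials in \eqref{def-dm} does not depend on $\omega$. Therefore the averaging loses nothing in a limit where single scattering dominates. For potentials we use the high frequency limit, as in \cite{Fa}. For sound speeds we use the low frequency limit, as in \cite{Lv}, where the exponentials become those of Calder\'on \cite{Ca}. The loss $e^{N\kappa}$ in Theorem \ref{key} is beaten by the factor $e^{-T\kappa}$ which the unobserved times carry, and this is why a finite time suffices.

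\smallskip
The plan of the paper is as follows. Section \ref{sec-pre} collects facts on Green functions and analytic functions. Theorem \ref{key} is proved in Section \ref{sec-cont}. In Section \ref{sec-fourier} we recover the Fourier transform of the medium, which gives Theorems \ref{main}(1), \ref{open} and \ref{speed}. Theorem \ref{main}(2) is proved in Section \ref{sec-lip}. Three lemmas of a standard kind are postponed to Section \ref{sec-tech}, and Appendix \ref{app} discusses the constants.

\section{Preliminaries}\label{sec-pre}

\subsection{Green functions and the echo}\label{subsec-green}
For $\Re s>0$, the operator $R_0(s)=(-\Delta+s^2)^{-1}$ is the convolution with
\begin{equation}\label{Phi}
\Phi_s(x)=c_n\,s^{\frac{n-3}2}\,|x|^{\frac{1-n}2}\,e^{-s|x|}\,\beta(s|x|),\qquad c_n=\tfrac12(2\pi)^{\frac{1-n}2},
\end{equation}
where $\beta(w)=(2w/\pi)^{1/2}e^wK_{n/2-1}(w)$ is holomorphic for $|\arg w|<\pi$. The asymptotic expansion of the Macdonald function \cite[Chapter VII]{W} gives, for $c>0$ and $l\geqslant0$,
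\begin{equation}\label{beta}
|\partial_w^l(\beta(w)-1)|\leqslant C_{c,l}\,|w|^{-l-1}\qquad\text{if }\Re w\geqslant0,\ |w|\geqslant c .
\end{equation}
Since $\big||\xi|^2+s^2\big|=\big|s+i|\xi|\big|\,\big|s-i|\xi|\big|\geqslant|s|\Re s$, we have
\begin{equation}\label{resolvent}
\|R_0(s)\|_{H^k\to H^k}\leqslant(|s|\Re s)^{-1}\qquad\text{for all }k .
\end{equation}

Choose $\gamma_0=\gamma_0(n,\Lambda)\geqslant1$ so large that, for $\Re s\geqslant\gamma_0$, the operator $R_0(s)q$ has norm at most $1/2$ on $L^2(\R^n)$ if $q\in\cQ(\Lambda)$, and also on $H^n(\R^n)$ if $q\in\cQ^n(\Lambda)$. The Laplace transform in time of $u_q(\cdot,\cdot\,;x)$ is the Green function
\begin{equation}\label{green}
G_q^x=\Phi_s^x-(1+R_0(s)q)^{-1}R_0(s)(q\Phi_s^x).
\end{equation}
It satisfies $G_q^x+R_0(s)(qG_q^x)=\Phi_s^x$. Thus $G_q^x=S_q\Phi_s^x$ on $B$, where $S_q=S_q(s)$ is the inverse of $1+R_0(s)q$ on $L^2(B)$. The Laplace transform of the echo is
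\begin{equation}\label{echo}
\widetilde b_q(x,s)=(G_q^x-\Phi_s^x)(x)=-\int_Bq\,\Phi_s^x\,G_q^x\,dz .
\end{equation}
It is holomorphic in $s$, and for $x$ in a compact subset of $X$,
\begin{equation}\label{echo-bound}
|\widetilde b_q(x,s)|\leqslant C|s|^{n-3}e^{-2(|x|-1)\Re s},\qquad \Re s\geqslant\gamma_0 .
\end{equation}
Hence \eqref{echo} can serve as the definition of $b_q(x,\cdot)$. This distribution is supported in $t\geqslant2(|x|-1)$, and $e^{-\gamma_0t}b_q(x,\cdot)$ is bounded in $H^{-n}(\R)$, locally uniformly in $x$.

For two potentials $q_1,q_2$, consider the linear operator
\begin{equation}\label{def-L}
\cL f(x,s)=\int_Bf\,G_{q_1}^x\,G_{q_2}^x\,dz .
\end{equation}
It is always defined for $f\in L^\infty(B)$, and for $f\in L^2(B)$ whenever the Green functions are bounded on $B$. We have
\begin{equation}\label{difference}
\widetilde b_{q_1}-\widetilde b_{q_2}=-\cL(q_1-q_2).
\end{equation}
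Indeed, insert $\Phi_s^x=G_{q_2}^x+R_0(q_2G_{q_2}^x)$ in the formula \eqref{echo} for $q_1$, do the same with the indices exchanged, and subtract. The terms containing $R_0$ cancel because its kernel is symmetric.

\subsection{Analytic continuation}
We use two classical facts.

\begin{lemma}\label{malgrange}
A smooth hypersurface $\Gamma\subset X$ which is not real analytic is a uniqueness set.
\end{lemma}

\begin{proof}
Suppose that a real analytic function $F\not\equiv0$ on $X$ vanishes on $\Gamma$. As $X$ is connected, the zero set of $F$ has dimension $n-1$ at each point of $\Gamma$. A theorem of Malgrange \cite[Chapter VI, Proposition 3.11]{Ma} states that a germ of a $C^\infty$ manifold contained in a real analytic germ of the same dimension is a germ of an analytic manifold. So $\Gamma$ is real analytic, a contradiction.
\end{proof}

\begin{lemma}\label{smallness}
Let $\Omega\subset\C^d$ be open and connected, let $W$ be a nonempty open subset of $\Omega\cap\R^d$, and let $Z\subset\Omega$ be compact. There are $C>0$ and $\alpha\in(0,1)$ such that every bounded holomorphic function $F$ on $\Omega$ satisfies
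$$\sup_Z|F|\leqslant C\,\|F\|_{L^2(W)}^{\alpha}\,\big(\sup_\Omega|F|\big)^{1-\alpha}.$$
\end{lemma}

A proof is included in Section \ref{sec-tech}.

\subsection{Notations}\label{subsec-not}
Functions on $B$ are extended by zero. We write $\widehat f(p)=\int e^{-ip\cdot z}f(z)\,dz$ and $\langle\tau\rangle=(1+|\tau|^2)^{1/2}$. The space $H^k(0,T)$ consists of the restrictions of elements of $H^k(\R)$, with the quotient norm.

Let $t_0\in(0,1]$ be a lower bound for the distance from the sources to $B$. For $T\geqslant3$ we fix $\chi_T\in C_c^\infty(0,T)$ and $\psi_T\in C^\infty(\R)$, with all derivatives bounded independently of $T$, such that $\psi_T=0$ on $(-\infty,T-1]$ and $\chi_T+\psi_T=1$ on $[t_0,\infty)$. Any echo $b$ at these sources splits as
\begin{equation}\label{split}
b=\chi_Tb+\psi_Tb .
\end{equation}

\section{Stability of the continuation from the diagonal}\label{sec-cont}

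In this section we prove Theorem \ref{key}. By homogeneity we assume $\|\K\|=1$, and we drop the subscript $\K$. Since $|\varrho|\leqslant|\sigma|+\kappa$, and since $\varrho$ is imaginary for real $\sigma\geqslant\kappa$, we have
\begin{equation}\label{m-bounds}
|m(\sigma,\theta)|\leqslant e^{4|\sigma|+2\kappa}\quad(\sigma\in\C),\qquad |m(\sigma,\theta)|\leqslant e^{2\sigma}\quad(\sigma\geqslant\kappa).
\end{equation}

\subsection{Extension of the diagonal}
For $\eta>0$, consider the connected open set
$$X_\eta=\big\{x+iy\in\C^n:\ |x|>1+\eta,\ |y|<(|x|-1)/2\big\}.$$

\begin{lemma}\label{extension}
For all $\kappa,\eta>0$, the function $d$ extends holomorphically to $X_\eta$. In particular it is real analytic on $X$. If $\kappa\geqslant1$, then
\begin{equation}\label{d-bound}
|d(x+iy)|\leqslant C(n,\eta)\,e^{-\kappa(|x|-1)}\qquad\text{on }X_\eta .
\end{equation}
\end{lemma}

\begin{proof}
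For $z\in\overline B$, the number $\sum_j(x_j+iy_j-z_j)^2$ has real part
$$|x-z|^2-|y|^2\geqslant\tfrac34(|x|-1)^2 .$$
Its principal square root $r$ is therefore holomorphic in $x+iy$, and $\Re r\geqslant\frac{\sqrt3}2(|x|-1)$. Replacing the distance by $r$ in \eqref{Phi} extends $\Phi_\kappa^x$ to a holomorphic function with values in $C(\overline B)$. For $\kappa\geqslant1$, by \eqref{beta}, its norm is at most
$$C\kappa^{\frac{n-3}2}e^{-\frac{\sqrt3}2\kappa(|x|-1)}\leqslant Ce^{-\frac12\kappa(|x|-1)}.$$
The lemma follows by applying $\K$.
\end{proof}

\subsection{Integrals over hyperplanes}
Fix $\theta\in S^{n-1}$ and write $m(\sigma)=m(\sigma,\theta)$.

\begin{lemma}\label{radon}
For $\kappa>0$ and $h>1$,
\begin{equation}\label{radon-formula}
\cR(h):=\int_{x\cdot\theta=h}d(x)\,dS(x)=\int_\kappa^\infty m(\sigma)\,e^{-2\sigma h}\,w(\sigma)\,d\sigma,
\end{equation}
where, with $|S^0|=2$,
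$$w(\sigma)=\frac{|S^{n-2}|}{4(2\pi)^{n-1}}\,\frac{(\sigma^2-\kappa^2)^{\frac{n-3}2}}{\sigma}.$$
The function $\cR$ extends holomorphically to $\Re h>1$. If $\kappa\geqslant1$, then $|\cR(h)|\leqslant C(n)$ for $\Re h>2$.
\end{lemma}

\begin{proof}
The map $F(x')=\Phi_\kappa^{x'+h\theta}$ is a Schwartz function on $\theta^\perp$ with values in $C(\overline B)$. Let $\xi\in\theta^\perp$ and $\sigma=(\kappa^2+|\xi|^2)^{1/2}$. The Fourier transform of $\Phi_\kappa(x'+v\theta)$ in $x'$ is the decaying fundamental solution of $-\partial_v^2+\sigma^2$, namely $e^{-\sigma|v|}/(2\sigma)$. Since $h-z\cdot\theta>0$ on $\overline B$, it follows that
$$\widehat F(\xi)=\frac{e^{-\sigma h}}{2\sigma}\,e_{\sigma\theta-i\xi}.$$
Apply the Fourier inversion formula in the first argument of $\K$, and then Fubini's theorem. This gives
\begin{align*}
\int_{\theta^\perp}\K\big(F(x'),F(x')\big)\,dx'
&=(2\pi)^{1-n}\int_{\theta^\perp}\K\big(\widehat F(\xi),\widehat F(-\xi)\big)\,d\xi\\
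&=(2\pi)^{1-n}\int_{\theta^\perp}\frac{e^{-2\sigma h}}{4\sigma^2}\,\K(e_{\sigma\theta-i\xi},e_{\sigma\theta+i\xi})\,d\xi .
\end{align*}
Write $\xi=|\xi|\omega$ and $\varrho=-i|\xi|$. Then $\varrho^2=\kappa^2-\sigma^2$ and
$$|\xi|^{n-2}\,d|\xi|=(\sigma^2-\kappa^2)^{\frac{n-3}2}\sigma\,d\sigma,$$
which proves \eqref{radon-formula}. The last integrand over $\theta^\perp$ is bounded by $\kappa^{-2}e^{-2|\xi|(\Re h-1)}$ for $\Re h>1$, and this gives the other two assertions.
\end{proof}

\subsection{Proof of Theorem \ref{key}}
If $d$ vanishes on a uniqueness set, then $d=0$ on $X$ by Lemma \ref{extension}. By \eqref{radon-formula} and the injectivity of the Laplace transform, $m=0$ on $(\kappa,\infty)$. As $m$ is entire and $\theta$ is arbitrary, part (1) follows.

For part (2), let $\kappa\geqslant1$ and $\varepsilon=\|d\|_{L^2(U)}$. Choose $\eta\in(0,1)$ with $U\subset X_\eta$. No constant below depends on $\kappa$, $\theta$ or $\K$.

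\smallskip
\textbf{Step 1: from $U$ to the hyperplanes.} Let $L\geqslant3$ be a number to be fixed in Step 3. Lemmas \ref{smallness} and \ref{extension} give $|d(x)|\leqslant C_L\varepsilon^{\alpha_L}$ for real $x$ with $2\leqslant|x|\leqslant L$. For $|x|\geqslant L$, we have $|d(x)|\leqslant Ce^{-\kappa L/2}e^{-|x|/2}$ by \eqref{d-bound}. Hence for real $h\geqslant2$,
\begin{equation}\label{eps1}
|\cR(h)|\leqslant\varepsilon_1:=C_L\varepsilon^{\alpha_L}+Ce^{-\kappa L/2}.
\end{equation}
We apply Lemma \ref{smallness} in the half-plane $\Re h>2$, with $W=(3,4)$, and obtain
\begin{equation}\label{R-disc}
\sup_{|h-7|\leqslant4}|\cR(h)|\leqslant C\varepsilon_1^{\alpha_1},
\end{equation}
where $\alpha_1\in(0,1)$ is an absolute constant.

\smallskip
\textbf{Step 2: inversion of the Laplace transform.} We test \eqref{radon-formula} against $\overline m$, regarded as a differential operator of infinite order in $h$. Write $m(\sigma)=\sum_jm_j\sigma^j$. Cauchy's estimate on the circle $|\sigma|=j/4$, together with \eqref{m-bounds} and Stirling's formula, gives
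$$|m_j|\leqslant e^{2\kappa+1}\,(j+1)\,\frac{4^j}{j!}.$$
In particular $\sum_j|m_j|\sigma^j\leqslant e^{2\kappa+1}(1+4\sigma)e^{4\sigma}$ for $\sigma>0$. On the other hand $|m(\sigma)|e^{-14\sigma}\leqslant e^{-12\sigma}$ for $\sigma\geqslant\kappa$. So we may integrate term by term:
$$\int_\kappa^\infty|m(\sigma)|^2e^{-14\sigma}w(\sigma)\,d\sigma=\sum_{j=0}^\infty\overline{m_j}\,(-2)^{-j}\,\cR^{(j)}(7).$$
By \eqref{R-disc}, $|\cR^{(j)}(7)|\leqslant Cj!\,4^{-j}\varepsilon_1^{\alpha_1}$. Thus the right-hand side is at most $Ce^{2\kappa}\varepsilon_1^{\alpha_1}$. On $[2\kappa,3\kappa]$ we have $w\geqslant C^{-1}\kappa^{n-4}$ and $e^{-14\sigma}\geqslant e^{-42\kappa}$. Therefore
\begin{equation}\label{m-L2}
\int_2^3|m(\kappa v)|^2\,dv\leqslant Ce^{46\kappa}\varepsilon_1^{\alpha_1}.
\end{equation}

\smallskip
\textbf{Step 3: continuation in the scattering angle.} By \eqref{m-bounds}, the function $v\mapsto m(\kappa v)$ is bounded by $e^{18\kappa}$ in the disc $|v|<4$. Lemma \ref{smallness} and \eqref{m-L2} yield
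$$\sup_{|\sigma|\leqslant\kappa}|m(\sigma)|\leqslant Ce^{23\kappa}\varepsilon_1^{\alpha_0}$$
with an absolute constant $\alpha_0\in(0,1)$. As $\alpha_0$ does not depend on $L$, we can now set
\begin{equation}\label{parameters}
L=48/\alpha_0,\qquad\alpha=\alpha_0\alpha_L,\qquad N=24/\alpha .
\end{equation}
Then \eqref{eps1} gives
$$\sup_{|\sigma|\leqslant\kappa}|m(\sigma)|\leqslant Ce^{23\kappa}\varepsilon^\alpha+Ce^{-\kappa}.$$
Finally $e^{23\kappa}\varepsilon^\alpha\leqslant(e^{N\kappa}\varepsilon)^\alpha(e^{-\kappa})^{1-\alpha}\leqslant e^{N\kappa}\varepsilon+e^{-\kappa}$. This completes the proof.\qed

\section{Recovery of the Fourier transform}\label{sec-fourier}

In this section we evaluate the mean amplitude at imaginary $\sigma$. Given $p\in\R^n$, write $p=|p|\theta$ with $\theta\in S^{n-1}$, and set
\begin{equation}\label{zeta}
\sigma=-\frac{i|p|}2,\qquad\varrho=\Big(\kappa^2+\frac{|p|^2}4\Big)^{1/2},\qquad\zeta_\pm=\sigma\theta\pm\varrho\omega .
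\end{equation}
Then $|\Re\zeta_\pm|=\varrho$, and $e_{\zeta_+}(z)\,e_{\zeta_-}(z)=e^{-ip\cdot z}$ for every $\omega$.

\subsection{High frequencies}
Put $\kappa_0=\max\{\gamma_0+1,2e^4\Lambda\}$.

\begin{lemma}\label{born}
Let $q\in\cQ(\Lambda)$ and $\kappa\geqslant\kappa_0$. Then $S_q(\kappa)$ has norm at most $2$ on $C(\overline B)$. If $\zeta\in\C^n$ and $|\Re\zeta|\leqslant\kappa+1$, then
$$\|e_{-\zeta}\,S_q(\kappa)e_\zeta-1\|_{C(\overline B)}\leqslant2e^4\Lambda/\kappa .$$
\end{lemma}

\begin{proof}
Choose $v\in\R^n$ with $|v|\leqslant\kappa-1$ and $|v-\Re\zeta|\leqslant2$. For $y,z\in\overline B$, the kernel of $e_{-\zeta}R_0(\kappa)e_\zeta$ is bounded in modulus by $e^4\Phi_\kappa(y-z)e^{-v\cdot(y-z)}$. Since $\Phi_\kappa>0$ and
$$\int_{\R^n}\Phi_\kappa(y)e^{-v\cdot y}\,dy=\frac1{\kappa^2-|v|^2}\leqslant\frac1\kappa,$$
the operator $e_{-\zeta}R_0(\kappa)q\,e_\zeta$ has norm at most $e^4\Lambda/\kappa\leqslant1/2$ on $C(\overline B)$. Both assertions follow from the Neumann series, the first with $\zeta=0$.
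\end{proof}

In the next proposition $f$ need not be the difference of the two potentials. This will matter in Section \ref{sec-lip}.

\begin{proposition}\label{linear}
Let $q_1,q_2\in\cQ(\Lambda)$ and $f\in L^2(B)$. Let $U$ and $N$ be as in Theorem \ref{key}. Then for $\kappa\geqslant\kappa_0$,
\begin{equation}\label{linear-estimate}
\|f\|_{H^{-n}}\leqslant Ce^{N\kappa}\|\cL f(\cdot,\kappa)\|_{L^2(U)}+C\kappa^{-1}\|f\|_{L^2},
\end{equation}
with $C=C(n,U,\Lambda)$. If $\cL f(\cdot,\kappa)$ vanishes on a uniqueness set for all large $\kappa$, then $f=0$.
\end{proposition}

\begin{proof}
Consider the bilinear form
\begin{equation}\label{form}
\K(u,v)=\int_Bf\,(S_{q_1}u)\,(S_{q_2}v)\,dz .
\end{equation}
Its diagonal is $\cL f(\cdot,\kappa)$, and $\|\K\|\leqslant C\|f\|_{L^2}$ by Lemma \ref{born}. Let $|p|\leqslant\sqrt\kappa$. Then $|\sigma|\leqslant\kappa$ and $\varrho\leqslant\kappa+1$ in \eqref{zeta}, so the same lemma gives
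$$|m_\K(\sigma,\theta)-\widehat f(p)|\leqslant C\kappa^{-1}\|f\|_{L^2}.$$
By Theorem \ref{key}(2), $|\widehat f(p)|$ is bounded by the right-hand side of \eqref{linear-estimate}. The function $\langle p\rangle^{-2n}$ is integrable, and it is at most $\kappa^{-2}$ for $|p|>\sqrt\kappa$. This proves \eqref{linear-estimate}.

If $\cL f(\cdot,\kappa)$ vanishes on a uniqueness set, it vanishes on $X$ by Lemma \ref{extension}. We then let $\kappa\to\infty$ in \eqref{linear-estimate}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
By \eqref{difference}, $\cL(q_1-q_2)(\cdot,\kappa)$ vanishes on $\Gamma$ for all large $\kappa$. The claim follows from Lemma \ref{malgrange} and Proposition \ref{linear}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{open}]
Take $T=N+2$, and put $b=b_{q_1}-b_{q_2}$. By \eqref{split}, for $\kappa\geqslant\kappa_0$,
$$\widetilde b(x,\kappa)=\big\langle b(x,\cdot),\chi_Te^{-\kappa t}\big\rangle+\big\langle e^{-\gamma_0t}b(x,\cdot),\psi_Te^{-(\kappa-\gamma_0)t}\big\rangle .$$
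The $H^n(\R)$-norms of the two test functions are at most $C\kappa^n$ and $C\kappa^ne^{-\kappa(T-1)}$. The first one is supported in $(0,T)$. Using \eqref{echo-bound} for the second term, we get
$$\|\widetilde b(\cdot,\kappa)\|_{L^2(U)}\leqslant C\kappa^n\big(\delta+e^{-(N+1)\kappa}\big).$$
Hence \eqref{difference} and \eqref{linear-estimate} imply
$$\|q_1-q_2\|_{H^{-n}}\leqslant Ce^{(N+1)\kappa}\delta+C\kappa^{-1}.$$
If $|\log\delta|\geqslant(N+2)\kappa_0$, we choose $\kappa=|\log\delta|/(N+2)$ and obtain the stated estimate. Otherwise it holds after increasing $C$. Uniqueness follows by letting $\delta\to0$, because $T$ does not depend on $\Lambda$.
\end{proof}

\subsection{Low frequencies}

\begin{proof}[Proof of Theorem \ref{speed}(1)]
The Laplace transform of the operator is
$$P(s)=-\Delta+s^2+V(s),\qquad V(s)=sa+s^2(c^{-2}-1).$$
It is invertible for all $\Re s>0$, since
$$\Re\big(\overline s\,(P(s)u,u)_{L^2}\big)\geqslant\Re s\,\big(\|\nabla u\|_{L^2}^2+|s|^2\|u/c\|_{L^2}^2\big).$$
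So \eqref{echo} and \eqref{difference} hold in this half-plane, with $V(s)$ in place of $q$.

Suppose that $(c_1,a_1)$ and $(c_2,a_2)$ have the same echo on $E$. For $0<\kappa\leqslant1$, the $L^1$-norm of $\Phi_\kappa$ on $\{|x|<2\}$ is at most $C(1+|\log\kappa|)$, while $\|V_j(\kappa)\|_{L^\infty}\leqslant C\kappa$. Hence for small $\kappa$ the operators $S_{V_j}=(1+R_0(\kappa)V_j(\kappa))^{-1}$ exist on $L^2(B)$ and on $C(\overline B)$, and they tend to the identity in norm as $\kappa\to0$.

Define $\K$ by \eqref{form}, with these operators and $f=V_1(\kappa)-V_2(\kappa)$. Its diagonal vanishes on $E$. Theorem \ref{key}(1) gives, for every $p\in\R^n$,
$$\int_{S^{n-1}\cap\theta^\perp}\int_B\big(V_1(\kappa)-V_2(\kappa)\big)\,(S_{V_1}e_{\zeta_+})\,(S_{V_2}e_{\zeta_-})\,dz\,d\omega=0 .$$
For fixed $p$, the vectors $\zeta_\pm$ in \eqref{zeta} stay bounded as $\kappa\to0$. So the product of the last two factors tends to $e^{-ip\cdot z}$, uniformly in $z$ and $\omega$. Dividing by $\kappa$ and passing to the limit, we find that the Fourier transform of $a_1-a_2$ vanishes. Thus $a_1=a_2$. Dividing by $\kappa^2$ now gives $c_1^{-2}=c_2^{-2}$.
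\end{proof}

\subsection{Surfaces}
In the plane, the average in \eqref{def-dm} is over two points, and reciprocity makes the two terms equal. The echo therefore determines the data for independent sources and receivers. We can then apply the following result, which rests on the work of Belishev and Kurylev \cite{BK} and Tataru \cite{T}.

\begin{known}[{\cite[Theorem 2]{HLOS}}]\label{HLOS}
Let $(M,g)$ be a smooth, complete, connected Riemannian manifold without boundary, of dimension at least two, and let $W\subset M$ be open and nonempty. For $F\in C_c^\infty(W\times(0,\infty))$, let $u^F$ solve $(\partial_t^2-\Delta_g)u^F=F$ with zero initial data. The smooth manifold $W$ and the map $F\mapsto u^F|_{W\times(0,\infty)}$ determine $(M,g)$ up to isometry.
\end{known}

\begin{proof}[Proof of Theorem \ref{speed}(2)]
Let $(M_1,g_1)$ and $(M_2,g_2)$ have the same echo on $E$. Fix $\kappa>0$, and let $G_j(x,y)$ be the kernel of $R_j=(-\Delta_{g_j}+\kappa^2)^{-1}$. Take $\chi\in C_c^\infty(B)$ equal to $1$ for $|x|\leqslant3/4$, and regard $1-\chi$ as a function on $M_j$ supported in the Euclidean end. For $u\in C(\overline B)$, put
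$$h_u=[\Delta,\chi]u=2\nabla\cdot(u\nabla\chi)-u\Delta\chi .$$
This is an element of $H^{-1}$, supported in a fixed compact part of the end. Hence
$$\K(u,v)=\big\langle(R_1-R_2)h_u,h_v\big\rangle$$
is a bounded symmetric bilinear form on $C(\overline B)$.

For $y\in X$, write $h_y$ for $h_{\Phi_\kappa^y}$. Then $G_j(\cdot,y)=(1-\chi)\Phi_\kappa^y-R_jh_y$. We evaluate this at $x\in X$, and use the same formula for $G_j(\cdot,x)$ in $(R_jh_y)(x)=\langle G_j(\cdot,x),h_y\rangle$. The result is
$$G_j(x,y)-\Phi_\kappa(x-y)=-\big\langle(1-\chi)\Phi_\kappa^x,h_y\big\rangle+\langle R_jh_x,h_y\rangle .$$
At $y=x$ this is the Laplace transform of the echo. The first term on the right does not depend on $j$, so
\begin{equation}\label{G-difference}
G_1(x,y)-G_2(x,y)=\K(\Phi_\kappa^x,\Phi_\kappa^y),\qquad x,y\in X,
\end{equation}
and $d_\K=0$ on $E$. By Theorem \ref{key}(1), $m_\K=0$.

Any two real vectors $\zeta,\zeta'$ of length $\kappa$ can be written as $\sigma\theta\pm\varrho\omega$ with $\omega\perp\theta$. Since $\K$ is symmetric, we conclude that $\K(e_\zeta,e_{\zeta'})=0$. The Fourier coefficients of $e_\zeta(z)$ with respect to $\arg\zeta$ are the functions $I_l(\kappa|z|)e^{il\arg z}$, $l\in\mathbb Z$. By Graf's addition formula \cite[Section 11.3]{W}, their closed span in $C(\overline B)$ contains $\Phi_\kappa^x$ for all $x\in X$. Thus \eqref{G-difference} vanishes for every $\kappa>0$. By the injectivity of the Laplace transform, the two maps of Theorem \ref{HLOS} agree for any disc $W\subset X$. So the surfaces are isometric.
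\end{proof}

\section{Lipschitz stability on hypersurfaces}\label{sec-lip}

In this section we prove Theorem \ref{main}(2). Real frequencies give the estimate up to a compact error, and the injectivity in Proposition \ref{linear} removes that error. This way of passing from injectivity to stability is well known, see \cite{SU2}.

Let $\Gamma$ surround $B$. Transversality is an open condition. So there are a concentric ball $B'$ of radius in $(1,2)$ and a neighborhood of $\Gamma$, such that each hypersurface in this neighborhood lies in a fixed compact subset of $\R^n\setminus\overline{B'}$ and projects diffeomorphically onto $S^{n-1}$ from every point of $\overline{B'}$. For $\gamma\geqslant\gamma_0$, define
$$\|\cL f\|_\gamma^2=\int_\Gamma\int_\R|\cL f(x,\gamma+i\tau)|^2\langle\tau\rangle^{5-n}\,d\tau\,dS(x).$$

\begin{proposition}\label{elliptic}
Let $\gamma\geqslant\gamma_0$. There is $C=C(n,\Gamma,\Lambda,\gamma)$ such that for all $q_1,q_2\in\cQ^{5n}(\Lambda)$ and $f\in L^2(B)$,
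\begin{equation}\label{elliptic-estimate}
\|\cL f\|_\gamma\leqslant C\|f\|_{L^2},\qquad\|f\|_{L^2}\leqslant C\|\cL f\|_\gamma+C\|f\|_{H^{-1}} .
\end{equation}
The constant is uniform for hypersurfaces near $\Gamma$.
\end{proposition}

\begin{proof}
Put $s=\gamma+i\tau$ and
\begin{equation}\label{def-A}
\cA f(x,\tau)=\int_Be^{-2i\tau|x-z|}A(x,z)f(z)\,dz,\qquad A(x,z)=\frac{e^{-2\gamma|x-z|}}{|x-z|^{n-1}} .
\end{equation}
Since $H^n(B')$ is an algebra, Lemma \ref{wkb} below gives
$$\cL f(x,s)=c_n^2s^{n-3}\Big(\cA f(x,\tau)+\cA(r_{x,\tau}f)(x,\tau)\Big),\qquad\|r_{x,\tau}\|_{H^n(B')}\leqslant C\langle\tau\rangle^{-1}.$$
Multiply $r_{x,\tau}$ by a fixed function in $C_c^\infty(B')$ equal to $1$ on $B$, and expand the product in a Fourier series on $(-\pi,\pi)^n$. The Cauchy--Schwarz inequality yields
\begin{equation}\label{remainder}
|\cA(r_{x,\tau}f)(x,\tau)|^2\leqslant C\langle\tau\rangle^{-2}\sum_{l\in\mathbb Z^n}\langle l\rangle^{-2n}\,|\cA(e_{il}f)(x,\tau)|^2 .
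\end{equation}
Note that $|s|^{2n-6}\langle\tau\rangle^{5-n}$ is comparable to $\langle\tau\rangle^{n-1}$. For $\tau_0\geqslant0$, denote by $[\,\cdot\,]_{\tau_0}$ the $L^2$-norm on $\Gamma\times\{|\tau|\geqslant\tau_0\}$ for the measure $\langle\tau\rangle^{n-1}d\tau\,dS$. By \eqref{remainder} and the upper bound in Lemma \ref{oscillatory}, the remainder has $[\,\cdot\,]_{\tau_0}$-norm at most $C\langle\tau_0\rangle^{-1}\|f\|_{L^2}$. Taking $\tau_0=0$ proves the first inequality.

For the second one we use the lower bound in Lemma \ref{oscillatory}, and the estimate $|\cA f(x,\tau)|\leqslant C\langle\tau\rangle\|f\|_{H^{-1}}$ for $|\tau|\leqslant\tau_0$. They give
\begin{align*}
\|f\|_{L^2}&\leqslant C[\cA f]_{\tau_0}+C_{\tau_0}\|f\|_{H^{-1}}\\
&\leqslant C\|\cL f\|_\gamma+C\langle\tau_0\rangle^{-1}\|f\|_{L^2}+C_{\tau_0}\|f\|_{H^{-1}},
\end{align*}
where $C$ does not depend on $\tau_0$. A large $\tau_0$ absorbs the middle term.
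\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Let $\gamma=\gamma_0+1$. We claim that
\begin{equation}\label{coercive}
\|f\|_{L^2}\leqslant C\|\cL f\|_\gamma
\end{equation}
for all $f\in L^2(B)$, all $q_1,q_2\in\cQ^{5n}(\Lambda)$ and all hypersurfaces in some neighborhood of $\Gamma$.

Suppose not. Then there are hypersurfaces $\Gamma_k\to\Gamma$, potentials $q_{1,k},q_{2,k}$ and functions $f_k$ with $\|f_k\|_{L^2}=1$, such that the corresponding norms $\|\cL_kf_k\|_\gamma$ tend to zero. After passing to a subsequence, $q_{j,k}\to q_j\in\cQ^n(\Lambda)$ in $C^n$, and $f_k\to f$ weakly in $L^2(B)$, hence strongly in $H^{-1}$. By \eqref{elliptic-estimate}, $f\neq0$.

Let $\cL$ be the operator \eqref{def-L} for the limit potentials. The Neumann series in \eqref{green} converges in $H^n$. So $G_q^x\in C(\overline B)$ depends continuously on $(q,x)\in\cQ^n(\Lambda)\times X$, and holomorphically on $s$ for $\Re s>\gamma_0$. Parametrize the hypersurfaces by the unit sphere. Then $\cL_kf_k\to\cL f$ pointwise, and Fatou's lemma gives $\|\cL f\|_\gamma=0$. By continuity in $x$ and holomorphy in $s$, we get $\cL f(x,s)=0$ for all $x\in\Gamma$ and $\Re s>\gamma_0$. Lemma \ref{malgrange} and Proposition \ref{linear} now give $f=0$. This contradiction proves \eqref{coercive}.

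Now take $f=q_1-q_2$ and $b=b_{q_1}-b_{q_2}$. Write $\|\cdot\|_*$ for the norm of $L^2(\Gamma;H^\mu(\R))$. By \eqref{difference} and Plancherel's theorem, \eqref{elliptic-estimate} and \eqref{coercive} say that
$$\|e^{-\gamma_0t}b\|_*\leqslant C\|f\|_{L^2},\qquad\|f\|_{L^2}\leqslant C\|e^{-\gamma t}b\|_* .$$
The first inequality gives the upper bound of the theorem for every $T$. In the second we use \eqref{split}. Multiplication by $\psi_Te^{-t}$ has norm at most $Ce^{-T}$ on $H^\mu(\R)$, so
$$\|f\|_{L^2}\leqslant C\|\chi_Te^{-\gamma t}b\|_*+Ce^{-T}\|f\|_{L^2},$$
with $C$ independent of $T$. We fix $T$ so large that the last term is absorbed. As $\chi_T$ has compact support in $(0,T)$, the lower bound follows.
\end{proof}

\section{Technical lemmas}\label{sec-tech}

Here we prove Lemma \ref{smallness} and the two lemmas used in Section \ref{sec-lip}. The arguments are classical, and we include them in order to have the exact statements needed above.

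\begin{proof}[Proof of Lemma \ref{smallness}]
We may assume that $\sup_\Omega|F|=1$, that $0\in W$, and that $\varepsilon=\|F\|_{L^2(W)}\leqslant1$. Denote by $D_r$ the closed polydisc of radius $r$ about $0$. Expansion in Legendre polynomials gives a constant $A=A(d)\geqslant2$ such that
$$\sup_{D_r}|P|\leqslant A^{k+1}r^{-d/2}\|P\|_{L^2([-r,r]^d)}$$
for all $r>0$ and all polynomials $P$ of degree at most $k$. Choose $r$ with $[-r,r]^d\subset W$ and $D_{A^2r}\subset\Omega$. The homogeneous terms of the Taylor series of $F$ are bounded by $1$ on $D_{A^2r}$. So the Taylor polynomial of degree $k$ differs from $F$ by at most $A^{-2k}$ on $D_r$. It follows that
$$\sup_{D_r}|F|\leqslant C(A^k\varepsilon+A^{-k})\qquad\text{for all }k\geqslant0,$$
and therefore $\sup_{D_r}|F|\leqslant C\varepsilon^{1/2}$. Hadamard's three circles theorem, applied on complex lines through the center, gives a three balls inequality in $\C^d$. Iterating it along finitely many chains of balls from $D_r$ to $Z$ proves the lemma.
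\end{proof}

\begin{lemma}\label{wkb}
Let $q\in\cQ^{5n}(\Lambda)$ and $\Re s=\gamma\geqslant\gamma_0$, and let $x$ lie in a compact set $Z\subset\R^n\setminus\overline{B'}$. Then on $B'$, with $\rho(z)=|z-x|$,
$$G_q^x=c_ns^{\frac{n-3}2}e^{-s\rho}\big(\rho^{\frac{1-n}2}+r\big),\qquad\|r\|_{H^n(B')}\leqslant C|s|^{-1},$$
where $C$ depends only on $n,\Lambda,\gamma,Z$ and $B'$.
\end{lemma}

\begin{proof}
Put $\phi=\rho^{(1-n)/2}\beta(s\rho)$. By \eqref{beta}, $\phi-\rho^{(1-n)/2}=O(|s|^{-1})$ in $C^k(\overline{B'})$ for every $k$. Away from $x$,
$$(-\Delta+s^2+q)(e^{-s\rho}v)=e^{-s\rho}(s\mathcal T+q-\Delta)v,\qquad\mathcal T=2\partial_\rho+\frac{n-1}\rho .$$
If $h$ vanishes near $x$, the solution of $\mathcal Tv=h$ that vanishes near $x$ is
$$v(z)=\frac{|z-x|}2\int_0^1t^{\frac{n-1}2}h\big(x+t(z-x)\big)\,dt .$$
This formula preserves $C^k$-regularity and polynomial bounds on derivatives. We use it to define $v_1,\dots,v_{2n}$ by
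$$\mathcal Tv_1=-q\phi,\qquad\mathcal Tv_{l+1}=(\Delta-q)v_l .$$
These functions vanish for $\rho<|x|-1$. The function $v_l$ has $5n-2l+2$ continuous derivatives, with polynomial bounds uniform in $s$, $x$ and $q$. Put $v=\sum_{l=1}^{2n}s^{-l}v_l$. Then
$$(s\mathcal T+q-\Delta)v=-q\phi+s^{-2n}(q-\Delta)v_{2n}.$$
Consequently $G_q^x-\Phi_s^x=c_ns^{(n-3)/2}(e^{-s\rho}v+v_*)$, where
$$(-\Delta+s^2+q)v_*=-s^{-2n}e^{-s\rho}(q-\Delta)v_{2n}.$$
The right-hand side is $O(|s|^{-n})$ in $H^n(\R^n)$. By \eqref{resolvent} and the choice of $\gamma_0$, we get $\|v_*\|_{H^n}\leqslant C|s|^{-n-1}$. Hence $\|e^{s\rho}v_*\|_{H^n(B')}\leqslant C|s|^{-1}$. The lemma follows with $r=\phi-\rho^{(1-n)/2}+v+e^{s\rho}v_*$.
\end{proof}

The last lemma is the ellipticity of a generalized Radon transform. The change of variables in its proof is the usual one, see \cite{Be}.

\begin{lemma}\label{oscillatory}
The operator \eqref{def-A} satisfies, for $f\in L^2(B)$,
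$$C^{-1}\|f\|_{L^2}^2-C\|f\|_{H^{-1}}^2\leqslant\int_\Gamma\int_\R|\cA f(x,\tau)|^2\langle\tau\rangle^{n-1}\,d\tau\,dS(x)\leqslant C\|f\|_{L^2}^2 .$$
The constant is uniform for hypersurfaces near $\Gamma$.
\end{lemma}

\begin{proof}
The region $|\tau|\leqslant1$ contributes at most $C\|f\|_{H^{-1}}^2$, and replacing $f$ by $\overline f$ exchanges the signs of $\tau$. So it suffices to treat $\tau>0$ with the weight $\tau^{n-1}$. By density we may take $f\in C_c^\infty(B)$. For $y,z\in B'$,
$$2\tau\big(|x-y|-|x-z|\big)=(y-z)\cdot\xi,\qquad\xi=2\tau\,\frac{y+z-2x}{|x-y|+|x-z|}.$$
The direction of $\xi$ is that from $x$ to the midpoint $(y+z)/2\in B'$. By the choice of $B'$, the map $(x,\tau)\mapsto\xi$ is a diffeomorphism from $\Gamma\times(0,\infty)$ onto $\R^n\setminus\{0\}$, depending smoothly on $y$ and $z$. It is linear in $\tau$. Hence
$$A(x,y)A(x,z)\,\tau^{n-1}d\tau\,dS(x)=J(y,z,\xi)\,d\xi,$$
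where $J$ is smooth, positive, and homogeneous of degree zero in $\xi$. Expanding the square gives the oscillatory integral
$$\int_\Gamma\int_0^\infty|\cA f|^2\tau^{n-1}\,d\tau\,dS=\iiint e^{i(y-z)\cdot\xi}J(y,z,\xi)\,f(z)\overline{f(y)}\,dz\,dy\,d\xi .$$
A neighborhood of $\xi=0$ contributes an operator with a smooth kernel. So this is the quadratic form of a pseudodifferential operator of order zero on $B'$, with positive principal symbol. The upper bound is its $L^2$-continuity. The lower bound follows from G{\aa}rding's inequality \cite[Section 18.1]{Ho} and interpolation between $L^2$ and $H^{-1}$. The constants depend on a positive lower bound for $J$ and on bounds for finitely many of its derivatives, so they are uniform near $\Gamma$.
\end{proof}

\appendix
\section{Dependency of constants}\label{app}

The exponent $N$ in Theorem \ref{key} is given by \eqref{parameters}. The number $\alpha_0$ is absolute, and $\alpha_L$ is determined by a chain of balls in $X_\eta$ from $U$ to the shell $2\leqslant|x|\leqslant L$. Thus the time $T=N+2$ and the constant in Theorem \ref{open} can be computed. We do not know the least possible time, or whether the logarithmic modulus is optimal for a small set $U$.

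The constants in Theorem \ref{main}(2) come from the compactness argument for \eqref{coercive} and are not explicit. Compactness can be avoided when the sources fill a shell $U=\{r_1<|x|<r_2\}$ with $r_1>1$. Let $f=q_1-q_2$, $b=b_{q_1}-b_{q_2}$ and $\gamma=\gamma_0+1$. Proposition \ref{elliptic} applies to each sphere in the shell. Integrating over the radii and interpolating between $L^2$ and $H^{-n}$, we get
$$\|f\|_{L^2}\leqslant C\|e^{-\gamma t}b\|_{L^2(U;H^\mu(\R))}+C\|f\|_{H^{-n}} .$$
We estimate the last term by \eqref{linear-estimate}, with a fixed $\kappa>\kappa_0$ so large that $C\kappa^{-1}\|f\|_{L^2}$ is absorbed. Since $\kappa>\gamma$, the norm $\|\widetilde b(\cdot,\kappa)\|_{L^2(U)}$ is bounded by a multiple of the first term on the right. Cutting off in time as in Section \ref{sec-lip} then gives the estimate of Theorem \ref{main}(2) with $U$ in place of $\Gamma$, and with computable $T$ and $C$.

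\end{document}
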